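\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theo}[propo]{Theorem}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[propo]{Definition}
\newtheorem*{notation}{Notation}

\def\F{\mathbb{F}}
\def\HH{\mathcal{H}}
\def\BM{\mathrm{BM}}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\Stab}{\mathop{\rm Stab}\nolimits}
\newcommand{\Ind}{\mathop{\rm Ind}\nolimits}

\begin{document}

\title[Representations of braid groups of subexponential dimension]{Irreducible representations of braid groups of subexponential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible representations of the braid group $B_n$ of dimension less than $2^{\lfloor n/5\rfloor}$, over an algebraically closed field of any characteristic. Up to a character, they are parametrised by irreducible representations of coloured braid groups on few strands, and each is a composition factor of an induced homological representation of Lawrence type. Earlier classifications concern dimensions linear in $n$. As an application, for $n\geq 60$ a faithful linear representation of $B_n$ has dimension at least $(n-4)(n-5)/2$. Thus the Lawrence--Krammer representation is asymptotically the smallest faithful one.
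\end{abstract}

\maketitle

\section{Introduction}

Let $B_n$ be the braid group on $n$ strands, with standard generators $\sigma_1,\ldots,\sigma_{n-1}$, and let $\F$ be an algebraically closed field. For $\lambda\in\F^\times$ let $\chi_\lambda$ be the character sending every $\sigma_i$ to $\lambda$. The modules $V\otimes\chi_\lambda$ are called the twists of a module $V$.

After the characters, the smallest representations of $B_n$ are the reduced Burau representation, of dimension $n-1$, with its composition factors, and the monomial representation of Tong, Yang and Ma \cite{TYM}, of dimension $n$. Larger examples arise from the homology of configuration spaces \cite{Law}. Among them is the Lawrence--Krammer representation, of dimension $n(n-1)/2$, which is faithful for generic complex parameters \cite{Big2,Kra}.

This paper concerns the problem of determining all the irreducible representations of $B_n$ whose dimension is small compared with a given function of $n$. Over the complex numbers, Formanek \cite{For} solved it for dimension at most $n-1$. Dimension $n$ was treated by Sysoeva \cite{Sys1} and by Formanek, Lee, Sysoeva and Vazirani \cite{FLSV}, and dimension $n+1$ by Sysoeva \cite{Sys2}; see \cite{HS} for a recent account. We know of no classification reaching beyond a linear function of $n$. Likewise, the lower bounds we know for the dimension of a faithful representation are linear in $n$ (see \cite{Br1}, which deals with pure braid groups). For the corresponding questions on surfaces of large genus, see \cite{Kor,KSZZ,Br2}. A related question of Birman and Brendle \cite{BB} is whether all finite-dimensional unitary representations of $B_n$ come from constructions like that of Long and Moody \cite{Lon}, an algebraic counterpart of Lawrence's.

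We solve the classification problem in an exponential range, and find that in this range every irreducible representation has a homological origin. Some terminology is needed. A \emph{colour} is either a pair $(\mathrm{arc},q)$ with $q\in\F^\times$, or a pair $(\mathrm{point},u)$ with $u\in\F^\times\setminus\{1\}$. The scalar $q$ or $u$ is its \emph{value}. A \emph{type} $\tau$ of size $r\geq0$ is a multiset of $r$ colours. We list them in some fixed order and use them to colour the strands of $B_r$. Let $B_\tau\leq B_r$ be the subgroup of braids preserving the colouring, and set $\nu(\tau)=|B_r:B_\tau|$.

\begin{maintheo}
Let $n\geq5$. To every type $\tau$ of size $r\leq (n-2)/4$ and every irreducible $\F B_\tau$-module $L$ there corresponds an irreducible $\F B_n$-module $V(\tau,L)$. It is a composition factor of an induced homological representation, and
$$\binom{n-2r}{r}\leq\frac{\dim V(\tau,L)}{\nu(\tau)\dim L}\leq\binom{n+r-1}{r}.$$
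Every irreducible $\F B_n$-module of dimension less than $2^{\lfloor n/5\rfloor}$ is isomorphic to $V(\tau,L)\otimes\chi_\lambda$ for a unique $\lambda$, a unique $\tau$ and, up to isomorphism, a unique $L$.
\end{maintheo}

The correspondence is made explicit in Theorem \ref{main2}. Every irreducible module $L$ occurs, so no shorter list of parameters is possible. We do not claim that the constant $5$ is optimal. The dimension estimate produces gaps like those found by James \cite{Jam} for the symmetric groups. The first two are as follows.

\begin{corol}\label{gap}
Let $V$ be an irreducible $\F B_n$-module.
\begin{itemize}
\item[(1)] If $n\geq60$ and $\dim V<(n-4)(n-5)$, then a twist of $V$ is trivial or is a composition factor of one of the following:
\begin{itemize}
\item[(a)] a specialisation of the reduced Burau representation;
\item[(b)] a module induced from a character of the stabiliser of one strand (the Tong--Yang--Ma family);
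\item[(c)] a module induced from a character of the stabiliser of a pair of strands;
\item[(d)] a specialisation of the Lawrence--Krammer representation.
\end{itemize}
If $\dim V<\binom{n-4}{2}$, then {\rm (c)} and {\rm (d)} can be omitted.
\item[(2)] If $n\geq85$, then either $\dim V\leq n(n-1)$ or $\dim V\geq\binom{n-6}{3}$.
\end{itemize}
\end{corol}

\begin{corol}\label{faithful}
For $n\geq60$, every faithful linear representation of $B_n$, over any field, has dimension at least $\binom{n-4}{2}$. Hence the least dimension of a faithful complex representation of $B_n$ is $n^2/2+O(n)$.
\end{corol}

Our starting point is the method by which Di Martino, Pellegrini and Zalesski \cite{DPZ} study almost cyclic elements of finite groups. If conjugates $h_1,\ldots,h_m$ of an element $h$ generate a group, then the spaces $(h_i-\lambda)V$ span every irreducible module $V$ on which $h$ is not scalar. So a large eigenspace of $h$ forces $V$ to be small. For $h=\sigma_1$ this is close to the use of the corank in \cite{Sys1}. We apply the spanning statement (Lemma \ref{span}) to commuting copies of $B_3$, and to the image of a product of several commuting operators $\sigma_i-1$. It then becomes a rule for cutting arcs, much like the calculus of forks in \cite{Big2,Kra}. This rule shows that the image of such a product determines the whole module, and not only a bound for its dimension.

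The proof has three parts: (i) a module of small dimension contains a non-zero vector satisfying an explicit system of equations attached to some type (Section \ref{small}); (ii) the solutions of that system determine an irreducible module (Section \ref{generated}); (iii) every possible space of solutions occurs in a homological representation (Section \ref{homol}). They are put together in Section \ref{final}.

\begin{notation}
All modules are finite-dimensional over $\F$. We view $B_n$ as the mapping class group of a closed round disc $D$ with $n$ punctures, numbered from left to right along its horizontal diameter. An \emph{arc} is an embedded arc in the interior of $D$ which joins two punctures and contains no other. For an arc $c$ we denote by $\sigma_c$ the positive half-twist along $c$, and we set $N_c=\sigma_c-1$ and $N_i=\sigma_i-1$. A \emph{system} $d=(d_1,\ldots,d_m)$ is a family of pairwise disjoint arcs, with no common ends. We write $N_d$ for the product of the commuting elements $N_{d_i}$. An \emph{$m$-disc} is a subdisc $\Delta$ containing exactly $m$ punctures, all in its interior, and $B(\Delta)\cong B_m$ is the subgroup supported in it. The standard $h$-disc containing the punctures $1,\ldots,h$ is denoted by $D_h$.
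\end{notation}

\section{Preliminaries}

\subsection{Eigenspaces and dimension bounds}

The first lemma is the spanning argument from the proof of \cite[Lemma 2.4]{DPZ}.

\begin{lemma}\label{span}
Let $H=\langle h_1,\ldots,h_m\rangle$ and let $M$ be an $\F H$-module. Then $(h-1)M\subseteq\sum_i(h_i-1)M$ for every $h\in H$.
\end{lemma}

\begin{proof}
Each $h_i$ preserves the sum and acts trivially on the quotient of $M$ by it. Hence so does $H$.
\end{proof}

The next two lemmas show that, conversely, small dimension constrains the eigenspaces of the generators. Passing to an eigenspace of one twist, regarded as a module for the twists commuting with it, is a familiar device (see, e.g., \cite{For,Kor}).

\begin{lemma}\label{half}
Let $W$ be an $\F B_n$-module with $0<\dim W<2^{s+1}$, where $n\geq2s+2$. Then there exist $\lambda\in\F^\times$ and $0\neq w\in W$ such that $\sigma_iw=\lambda w$ for all $i>2s$.
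\end{lemma}

\begin{proof}
Let $x$ be a non-scalar operator on a space $Y$. Then $Y$ has a non-zero subspace of dimension at most $\frac12\dim Y$ which is stable under the centraliser of $x$. Indeed, if $x$ has two distinct eigenvalues, take an eigenspace of least dimension. If it has a single eigenvalue $\mu$, take the image of the last non-zero power of $x-\mu$, an operator of square zero.

Put $W_0=W$. Suppose that $W_j$ is a non-zero module for $\langle\sigma_{2j+1},\ldots,\sigma_{n-1}\rangle$ with $\dim W_j<2^{s+1-j}$. If $\sigma_{2j+1}$ is a scalar on $W_j$, then its conjugates $\sigma_{2j+2},\ldots,\sigma_{n-1}$ are the same scalar, and we are done. Otherwise the first paragraph, with $x=\sigma_{2j+1}$, provides $W_{j+1}$. The process stops for some $j\leq s$.
\end{proof}

\begin{lemma}\label{comm}
Let $\Delta_1,\ldots,\Delta_k$ be disjoint subdiscs of $D$, and let $c_i,f_i$ be arcs in $\Delta_i$. If $\prod_i(\sigma_{c_i}-\sigma_{f_i})$ is non-zero on a module $W$ for $\prod_iB(\Delta_i)$, then $\dim W\geq2^k$.
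\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being clear. Set $x=\prod_{i\geq2}(\sigma_{c_i}-\sigma_{f_i})$ and $Y=xW$. Let $A$ and $\bar A$ be the images of $\F B(\Delta_1)$ in $\End W$ and $\End Y$.

Suppose that $\bar A$ is a local algebra. Then its group of units is nilpotent. So the image of $B(\Delta_1)$ in $\bar A$ is nilpotent with cyclic abelianisation, and hence cyclic. The conjugate elements $\sigma_{c_1}$ and $\sigma_{f_1}$ then agree on $Y$, a contradiction.

Thus $\bar A$ has an idempotent other than $0$ and $1$, which lifts to an idempotent $e\in A$. The summands $eW$ and $(1-e)W$ are stable under $\prod_{i\geq2}B(\Delta_i)$, and $x$ is non-zero on both. Each has dimension at least $2^{k-1}$.
\end{proof}

\subsection{Configurations}

A \emph{configuration} $\kappa$ is a finite set of pairwise disjoint \emph{particles}, taken up to isotopy. A particle is either an arc or a single puncture; in the latter case we call it a \emph{point}. The \emph{size} of $\kappa$ is the number of its particles. A puncture or an arc is \emph{free} if it meets no particle. We always assume that there is a free puncture.

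Let $K_\kappa\leq B_n$ consist of the braids in which the free punctures move in the complement of the particles, while the particles stay fixed. A path from a free puncture to a particle, otherwise avoiding punctures and particles, defines an element of $K_\kappa$: the puncture follows the path, goes once positively round the particle, and returns. We call this element a \emph{loop} round the particle. We use the following standard facts about braid groups of planar surfaces (see \cite{Bir,KT} for background).

\begin{itemize}
\item[(F1)] Choose an embedded tree whose vertices are the free punctures and whose edges are free arcs. Join each particle to a free puncture by a path, these paths being disjoint from the tree and from each other except at their ends. Then $K_\kappa$ is generated by the half-twists along the edges and the loops defined by the paths.
\item[(F2)] Up to isotopy, $K_\kappa$ is transitive on each of the following sets: the free arcs; the arcs which join a given puncture of a particle to a free puncture and otherwise avoid the particles; the $m$-discs which contain a given particle and avoid the others. In particular, the half-twists along free arcs are conjugate in $K_\kappa$, and so are the loops round a given particle.
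\end{itemize}

For (F1), the half-twists generate the braid group of a disc neighbourhood of the tree, and the loops run through generators of the fundamental group of the complement of the particles. For (F2), one shrinks the arc or the disc, dragging its free punctures along.

A configuration is \emph{coloured} if each arc carries a colour $(\mathrm{arc},q)$ and each point a colour $(\mathrm{point},u)$. The coloured configurations of a given type $\tau$ form one $B_n$-orbit. In the \emph{standard} one, the particles lie from left to right on the horizontal diameter, in the chosen order, and are followed by the free punctures. Doubling the strands that correspond to arcs gives a homomorphism from $B_\tau$ to its stabiliser.

\begin{itemize}
\item[(F3)] The stabiliser $\Stab(\kappa)$ of the standard configuration $\kappa$ is generated by the half-twists along its arcs, by $K_\kappa$, and by the image of $B_\tau$.
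\end{itemize}

Indeed, collapsing each arc to a puncture is a homomorphism on $\Stab(\kappa)$ whose kernel is generated by those half-twists. Forgetting the free punctures then leads to $B_\tau$, with kernel the image of $K_\kappa$.

\subsection{The spaces $W_\kappa$}

\begin{defi}\label{Wk}
Let $W$ be an $\F B_n$-module and $\kappa$ a coloured configuration. We denote by $W_\kappa$ the space of all $w\in W$ with the following properties.
\begin{itemize}
\item[(1)] The half-twists along free arcs fix $w$, and a loop round a particle multiplies $w$ by the value of that particle.
\item[(2)] Let $c$ be an arc of $\kappa$, of value $q$. Let $c'$ be an arc joining an end of $c$ to a free puncture and otherwise avoiding the particles. Then
\begin{equation}\label{bur}
\sigma_cw=-qw\quad\text{and}\quad N_cN_{c'}w=qw.
\end{equation}
\end{itemize}
\end{defi}

Clearly $W_{b\kappa}=bW_\kappa$ for $b\in B_n$. If $\kappa$ is standard of type $\tau$, we write $W_\tau=W_\kappa$. This is an $\F B_\tau$-module, on which the other generators in (F3) act by scalars depending only on $\tau$. If $w$ is an eigenvector of $K_\kappa$, then by (F2) it suffices to check \eqref{bur} for one choice of $c'$, since $\sigma_c$ exchanges the ends of $c$.

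The equations \eqref{bur} say that $w$ generates a quotient of the reduced Burau module of $B_3$:

\begin{lemma}\label{B3}
Suppose that $\sigma_1w=-qw$ and $N_1N_2w=qw$, and set $y=N_2w$. Then
$$\sigma_2w=w+y,\qquad\sigma_1y=y+qw,\qquad\sigma_2y=-qy,\qquad\sigma_2\sigma_1^2\sigma_2w=qw.$$
\end{lemma}

\begin{proof}
The first two equalities are immediate, and they give $\sigma_1\sigma_2w=y$. Hence $\sigma_2y=\sigma_1\sigma_2\sigma_1w=-qy$. Finally, $\sigma_2\sigma_1^2\sigma_2w=\sigma_2(y+qw)=qw$.
\end{proof}

\section{Modules of small dimension}\label{small}

In this section $n\geq5$, $s=\lfloor n/5\rfloor-1$, and $W$ is a non-zero $\F B_n$-module with $\dim W<2^{s+1}$. We prove the following.

\begin{propo}\label{exist}
After replacing $W$ by a twist, we have $W_\tau\neq0$ for some type $\tau$ of size at most $s$.
\end{propo}

If $s=0$ then $\dim W=1$ and the empty type will do. So assume that $s\geq1$. A configuration of size at most $s$ then has at least $n-2s\geq8$ free punctures.

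Let $\kappa$ be such a configuration, not yet coloured, and let $c$ be one of its arcs. Consider the following condition on a vector $w$.

\begin{itemize}
\item[(Q)] If $\Delta'$ is a $4$-disc containing $c$ and avoiding the other particles, and $\alpha,\beta$ are disjoint arcs in $\Delta'$, then $N_\alpha N_\beta$ annihilates $\F B(\Delta')w$.
\end{itemize}

We say that $w\neq0$ is \emph{adapted} to $\kappa$ if it is an eigenvector of $K_\kappa$, is fixed by the half-twists along free arcs, and satisfies at each arc of $\kappa$ either (Q) or \eqref{bur} for some $q\in\F^\times$. For an eigenvector of $K_\kappa$ it suffices, by (F2), to check (Q) for one disc $\Delta'$.

\begin{lemma}\label{top}
After replacing $W$ by a twist, there is a vector adapted to a system of at most $s$ arcs.
\end{lemma}

\begin{proof}
Let $W^h$ be the space of vectors fixed by $\sigma_{h+1},\ldots,\sigma_{n-1}$. It is stable under $B(D_h)$, and $W^h\subseteq W^{h+1}$. By Lemma \ref{half} we may twist $W$ so that $W^{2s}\neq0$. Call $k$ \emph{attainable} if $N_cW^{2s+k}\neq0$ for some system $c$ of $k$ arcs in $D_{2s+k}$. Thus $0$ is attainable.

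We claim that $s+1$ is not. Let $c$ be a system of $s+1$ arcs in $D_{3s+1}$. As $n\geq5s+5$, there are $s+1$ disjoint segments $f_a$ joining consecutive punctures outside $D_{3s+1}$. There are also disjoint $4$-discs $\Delta_a\supseteq c_a\cup f_a$. On $W^{3s+1}$ the operator $N_c$ agrees with $\prod_a(\sigma_{c_a}-\sigma_{f_a})$, which vanishes by Lemma \ref{comm}. This proves the claim.

So there is $k\leq s$ such that $k$ is attainable and $k+1$ is not. Put $h=2s+k$. Choose a system $c$ of $k$ arcs in $D_h$ with $T=N_cW^h\neq0$, and regard it as a configuration. We have
\begin{equation}\label{max}
N_dW^{h+1}=0\quad\text{for every system $d$ of $k+1$ arcs in }D_{h+1}.
\end{equation}
Hence the half-twists along free arcs in $D_{h+1}$ fix $T$ pointwise. So do $\sigma_{h+1},\ldots,\sigma_{n-1}$, as they commute with $N_c$.

The disc $D_h$ contains $2s-k\geq k$ free punctures. Join the arcs $c_a$ to distinct free punctures by disjoint paths in $D_h$. The resulting loops commute with each other and with $N_c$, and they preserve $W^h$. So they have a common eigenvector $w=N_cv\in T$, with $v\in W^h$. Apply (F1) to a tree made of free arcs in $D_{h+1}$ and of the segments $[i,i+1]$ with $i>h$. It follows that $w$ is an eigenvector of $K_c$. By (F2), it is fixed by all half-twists along free arcs.

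Finally, $D_{h+1}$ has at least two free punctures, so it contains a $4$-disc $\Delta'$ as in (Q) for the arc $c_a$. If $\alpha,\beta$ are disjoint arcs in $\Delta'$ and $b\in B(\Delta')$, then
$$N_\alpha N_\beta\,bw=N_\alpha N_\beta\Big(\prod_{l\neq a}N_{c_l}\Big)\,bN_{c_a}v=0$$
by \eqref{max}. Thus (Q) holds at every arc.
\end{proof}

\begin{lemma}\label{local}
After the same twist, there is a vector adapted to a configuration of size at most $s$ and satisfying \eqref{bur} at each of its arcs.
\end{lemma}

\begin{proof}
Let $w$ be adapted to $\kappa$, and suppose that \eqref{bur} fails at the arc $c$, so that (Q) holds there. We show how to reduce the number of such arcs without changing the size.

Choose a $4$-disc $\Delta'$ as in (Q). Conjugating, we may assume that $\Delta'=D_4$ and $c=[1,2]$. Set $M=\F B(D_3)w$. Let $K'\leq K_\kappa$ be the group in which the free punctures other than $3$ move in the complement of $D_3$ and of the other particles. It commutes with $B(D_3)$, so it acts on $M$ by the same character as on $w$. The conditions at the other arcs of $\kappa$ can be tested in discs disjoint from $D_4$. Hence every vector of $M$ satisfies those which $w$ does, for these choices of discs.

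Consider the element
$$Z=\sigma_1\sigma_2\sigma_1-\sigma_1\sigma_2-\sigma_2\sigma_1+\sigma_1+\sigma_2-1.$$
Expanding and using the braid relation, we get the identity (compare \cite{Sys1})
\begin{equation}\label{Z}
Z=N_1N_2N_1+\sigma_1N_1=N_2N_1N_2+\sigma_2N_2.
\end{equation}
In particular, $ZM\subseteq N_1M\cap N_2M$.

\smallskip
(I) Suppose that $ZM\neq0$ or $N_1M=0$. For $i=1,2,3$ let $\rho_i$ be the half-twist along the arc from $i$ to $4$ in the lower half of $D_4$. If $ZM\neq0$, pick $0\neq w'\in ZM$. By (Q), $w'$ is fixed by $\rho_3$ since $w'\in N_1M$, and by $\rho_1$ since $w'\in N_2M$. If $N_1M=0$, then $B(D_3)$ acts trivially on $M$. So $w'=w$ is fixed by $B(D_4)$, and in particular by $\rho_1$ and $\rho_3$.

The product of $\rho_1^2,\rho_2^2,\rho_3^2$, in a suitable order, is the braid in which the puncture $4$ encircles $D_3$. This lies in $K'$. Therefore $w'$ is an eigenvector of $\rho_2^2$. Let $\kappa'$ be obtained from $\kappa$ by replacing $c$ with the point $2$. By (F1), $K_{\kappa'}$ is generated by $K'$, $\rho_1$, $\rho_3$ and $\rho_2^2$. Hence $w'$ is adapted to $\kappa'$.

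\smallskip
(II) Suppose that $ZM=0$ and $N_1M\neq0$. Pick an eigenvector $w'\in N_1M$ of $\sigma_1$, with eigenvalue $-q$, say. By \eqref{Z}, $N_1N_2w'=-\sigma_1w'=qw'$, so \eqref{bur} holds at $c$. By (Q), $\sigma_3$ fixes $w'$. By Lemma \ref{B3}, $w'$ is an eigenvector of the loop $\sigma_2\sigma_1^2\sigma_2$. These two elements and $K'$ generate $K_\kappa$, by (F1). Hence $w'$ is adapted to $\kappa$.

\smallskip
In both cases $w'$ still satisfies \eqref{bur} wherever $w$ did. The statement now follows from Lemma \ref{top} by repeating this step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Take $w$ and $\kappa$ as in Lemma \ref{local}. Assign to each particle the eigenvalue on $w$ of a loop round it. For an arc this is the scalar $q$ in \eqref{bur}, by Lemma \ref{B3}. If no point is assigned the value $1$, we obtain a coloured configuration with $w\in W_\kappa$, as required.

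Suppose that some point has value $1$. We may assume that it is the puncture $1$, and that $D_3$ meets no other particle. If $\sigma_1w=w$, we delete this point. By (F1), $w$ is adapted to the remaining configuration.

Otherwise set $w'=N_1w\neq0$, and replace the point by the arc $[1,2]$, obtaining $\kappa'$. The group $K_{\kappa'}$ lies in $K_\kappa$ and commutes with $\sigma_1$, so it acts on $w'$ as it does on $w$. The stabiliser $\langle\sigma_1^2,\sigma_2\rangle$ of the puncture $1$ in $B(D_3)$ fixes $w$. So $\F B(D_3)w$ is a quotient of the permutation module with basis $e_1,e_2,e_3$, where $e_1\mapsto w$ and $e_2-e_1\mapsto w'$. The vector $e_2-e_1$ satisfies \eqref{bur} with $q=1$, and hence so does $w'$.

Neither operation affects the equations or the values at the other particles, since these can be tested away from $D_3$. So all points of value $1$ can be removed in turn.
\end{proof}

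\section{The modules generated by subspaces of $W_\kappa$}\label{generated}

Throughout this section $\kappa$ is a coloured configuration of type $\tau$ and size $r$, with $n\geq4r+2$. We assume that $W$ is generated by a $\Stab(\kappa)$-submodule $U\subseteq W_\kappa$. For $e=b\kappa$, where $b\in B_n$, the subspace $U_e=bU\subseteq W_e$ is well defined, and
$$W=\sum_eU_e,$$
where $e$ runs over the configurations of type $\tau$.

\subsection{Cutting arcs}

\begin{lemma}\label{cut}
Let $c$ be an arc of $e$, and let $\Delta$ be a $3$-disc containing $c$ and avoiding the other particles. For an arc $\alpha$ in $\Delta$, let $e[\alpha]$ be obtained from $e$ by replacing $c$ with $\alpha$. Then:
\begin{itemize}
\item[(1)] $N_\alpha U_e\subseteq U_{e[\alpha]}$;
\item[(2)] if the arcs $\alpha,\beta$ in $\Delta$ meet only in one common end, up to isotopy, then $U_e\subseteq U_{e[\alpha]}+U_{e[\beta]}$.
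\end{itemize}
\end{lemma}

\begin{proof}
Let $M=\F B(\Delta)U_e$, and let $c'\subseteq\Delta$ be as in Definition \ref{Wk}. By Lemma \ref{B3}, $M=U_e+N_{c'}U_e$. Hence $N_cM=U_e$, by \eqref{bur}. Every arc $\alpha$ in $\Delta$ is the image of $c$ under an element of $B(\Delta)$, so $N_\alpha M=U_{e[\alpha]}$. This gives (1). In (2), the conjugates $\sigma_\alpha,\sigma_\beta$ of $\sigma_c$ generate $B(\Delta)$. Thus $N_cM\subseteq N_\alpha M+N_\beta M$, by Lemma \ref{span}.
\end{proof}

Let $d$ be a system of $r$ arcs. We say that $e$ is \emph{attached} to $d$ if its particles can be numbered so that $d_i$ joins a free puncture to a puncture of the $i$-th particle, and otherwise avoids the particles. We say that a configuration $f$ of size $r$ \emph{lies on} $d$ if each $d_i$ contains a particle of $f$. That particle is $d_i$ itself or one of its ends.

\begin{lemma}\label{att}
Let $e$ be attached to $d$. Then $N_d$ is injective on $U_e$. Moreover $N_dU_e\subseteq\sum_fU_f$, where $f$ runs over the configurations lying on $d$ whose particle on $d_i$ has the colour of the $i$-th particle of $e$, for all $i$.
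\end{lemma}

\begin{proof}
If the $i$-th particle is an arc $c$ of value $q$, then $q^{-1}N_cN_{d_i}$ is the identity on $U_e$. If it is a point of value $u$, then $\sigma_{d_i}^2$ is a loop round it, and $(u-1)^{-1}(\sigma_{d_i}+1)N_{d_i}$ is the identity on $U_e$. The factors belonging to different $i$ have disjoint supports, so $N_d$ is injective on $U_e$.

For the second assertion apply the $N_{d_i}$ one at a time. For an arc use Lemma \ref{cut}(1). For a point use $N_{d_i}U_e\subseteq U_e+U_{\sigma_{d_i}e}$.
\end{proof}

The following lemma is the main step of the paper.

\begin{lemma}\label{surg}
Let $d$ be a system of $m\geq r$ arcs, where $n\geq2m+2r$. If $m>r$, then $N_dW=0$. If $m=r$, then $N_dW\subseteq\sum_fU_f$, where $f$ runs over the configurations of type $\tau$ lying on $d$.
\end{lemma}

\begin{proof}
Let $E$ be the set of ends of the arcs $d_i$. Call $e$ \emph{anchored} if each of its arcs has an end outside $E$.

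Suppose that an arc $c$ of $e$ has both ends in $E$. The other particles contain at most $2r-2$ punctures, so there is a free puncture $p\notin E$. Choose a $3$-disc containing $c$ and $p$ and avoiding the other particles. Apply Lemma \ref{cut}(2) to two arcs joining $p$ to the ends of $c$. Repeating this, we see that $W$ is the sum of the $U_e$ with $e$ anchored.

Represent an anchored $e$ so that it meets $d$, away from the punctures, in finitely many transverse crossings. Call $e$ \emph{reduced} if no arc $d_i$ with a free end contains a crossing.

Suppose that $e$ is not reduced. Let $p$ be a free end of an arc $d_i$ which contains a crossing, and let $x$ be the crossing on $d_i$ nearest to $p$. Let $\delta$ be the segment of $d_i$ from $x$ to $p$. Let $c$ be the arc of $e$ through $x$, and let $z\notin E$ be an end of $c$. A thin neighbourhood of $c\cup\delta$ is a $3$-disc avoiding the other particles. It contains the following two arcs:
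\begin{itemize}
\item[] $\alpha$ follows $c$ from $z$ until just before $x$, and then runs alongside $\delta$ to $p$;
\item[] $\beta$ is obtained from $c$ by pushing the crossing $x$ along $\delta$ and over $p$.
\end{itemize}
Up to isotopy, $\alpha$ and $\beta$ meet only in $z$. Hence $U_e\subseteq U_{e[\alpha]}+U_{e[\beta]}$, by Lemma \ref{cut}(2). Both $e[\alpha]$ and $e[\beta]$ are anchored, and both have fewer crossings with $d$ than $e$ has. By induction, $W$ is the sum of the $U_e$ with $e$ anchored and reduced.

Take such an $e$. If both ends of some $d_i$ are free, then $d_i$ is a free arc, and so $N_dU_e=0$. Otherwise each $d_i$ has an end belonging to a particle. Each particle contains at most one puncture of $E$, so $m=r$ and each $d_i$ has exactly one such end. Its other end is free, and therefore $d_i$ contains no crossing. Thus $e$ is attached to $d$, and Lemma \ref{att} applies.
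\end{proof}

\subsection{Recovering $U$ from $W$}

We first observe that colours can be read off from eigenvalues. Let $d$ be a system of $r$ arcs. Regarding $d$ as a configuration, choose a loop $x_i$ round each $d_i$. Let $f$ be any coloured configuration lying on $d$. Then $\sigma_{d_i}^2$ and $x_i$ act on $W_f$ by scalars, namely
\begin{equation}\label{eig}
(\sigma_{d_i}^2,x_i)=
\begin{cases}
(q^2,q)&\text{if $d_i$ is an arc of $f$ of value }q,\\
(u,u)&\text{if $d_i$ contains a point of $f$ of value }u.
\end{cases}
\end{equation}
In the second case this holds because $x_i$ is the product of a loop round the point and the square of a half-twist along a free arc. Since $u\neq1$, different colours give different pairs.

\begin{propo}\label{rigid}
We have $W_\kappa=U$. If $\tau'\neq\tau$ is a type of size $m$, where $r\leq m\leq(n-2)/4$, then $W_{\tau'}=0$.
\end{propo}

\begin{proof}
Let $\kappa'$ be any coloured configuration of size $m$ in the given range, and let $w\in W_{\kappa'}$. Join its particles to distinct free punctures by disjoint arcs $c'_i$ which otherwise avoid the particles.

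If the $i$-th particle is an arc of value $q$, call it $d_i$; then $w=q^{-1}N_{d_i}N_{c'_i}w$. If it is a point of value $u$, set $d_i=c'_i$; then $w=(u-1)^{-1}N_{d_i}(\sigma_{d_i}+1)w$. The factors belonging to different $i$ commute, so $w\in N_dW$. If $m>r$, then $w=0$ by Lemma \ref{surg}.

Let $m=r$. Then $\kappa'$ lies on $d$. By Lemma \ref{surg}, $w=\sum_fw_f$ with $w_f\in U_f$, where $f$ has type $\tau$ and lies on $d$. Common eigenvectors of a family of operators with different systems of eigenvalues are linearly independent. So, by \eqref{eig}, we may discard from the sum every $f$ whose colour on some $d_i$ differs from that of $\kappa'$. In particular, $w=0$ unless $\kappa'$ has type $\tau$.

The remaining $f$ can differ from $\kappa'$ only in the choice of the end of $d_i$ occupied by a point. Let $p\in d_i$ be a point of $\kappa'$, of value $u$. Choose an arc $a$ from $p$ to a puncture outside $d$, otherwise avoiding $d$. Then $\sigma_a^2$ multiplies $w$ by $u$. It multiplies $w_f$ by $u$ if $p$ is a point of $f$, and by $1$ if not. Discarding terms as before, we are left with $f=\kappa'$ only. Thus $w\in U_{\kappa'}$, and the choice $\kappa'=\kappa$ gives $W_\kappa=U$.
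\end{proof}

\begin{lemma}\label{lower}
We have $\dim W\geq\binom{n-2r}{r}\,\nu(\tau)\dim U$.
\end{lemma}

\begin{proof}
Consider the sets $J=\{i_1<\cdots<i_r\}\subseteq\{1,\ldots,n-r-1\}$ containing no two consecutive integers. There are $\binom{n-2r}{r}$ of them. Let $d(J)$ be the system of segments $[i_a,i_a+1]$. For each of the $\nu(\tau)$ orderings $\omega$ of the colours, define a configuration $e(J,\omega)$ as follows. Its $a$-th particle has the $a$-th colour. It is either the point $i_a$, or the arc from $i_a$ to $n+1-a$ in the lower half of $D$. These arcs are nested, hence disjoint, and $e(J,\omega)$ is attached to $d(J)$.

It suffices to show that the sum of the spaces $U_{e(J,\omega)}$ is direct. Suppose that $\sum w_{J,\omega}=0$, with $w_{J,\omega}\in U_{e(J,\omega)}$ not all zero. Among the sets $J$ contributing a non-zero term, choose one with $\sum_ai_a$ maximal.

The operator $N_{d(J)}$ annihilates $U_{e(J',\omega)}$ unless every segment of $d(J)$ has an end in $J'$. This requires $i'_a\in\{i_a,i_a+1\}$ for all $a$. By maximality, we get $\sum_\omega N_{d(J)}w_{J,\omega}=0$. By Lemma \ref{att} and \eqref{eig}, the terms of this sum lie in different common eigenspaces, so each is zero. The injectivity in Lemma \ref{att} now gives $w_{J,\omega}=0$ for all $\omega$, a contradiction.
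\end{proof}

\section{The homological representations}\label{homol}

Here we use Lawrence's construction \cite{Law}, in the Borel--Moore form of \cite{Big3}, with coloured points and coefficients of higher rank.

Let $\kappa$ be the standard configuration of a type $\tau$ of size $r\leq(n-2)/4$. Suppose that it has $k$ arcs $c_1,\ldots,c_k$ and $j=r-k$ points. Call these $j$ punctures \emph{marked}, and the other $n-j$ punctures \emph{ordinary}. Place a \emph{mobile} point at the middle of each $c_a$, with the colour of $c_a$.

Let $X$ be the configuration space of the $n$ punctures in the interior of $D$. Let $Y$ be the configuration space of the punctures together with the $k$ mobile points, which may lie anywhere in $D$. In both spaces the ordinary punctures are unordered, and so are the points of any one colour. The projection $Y\to X$ is a fibre bundle. Its fibre $C$ is the space of coloured configurations of $k$ points in the punctured disc. The group $\pi_1(X)$ is the subgroup of $B_n$ preserving the marked punctures and their colours.

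Deleting the ordinary strands gives a homomorphism $\varphi:\pi_1(Y)\to B_\tau$. For each colour $z$ occurring in $\tau$, let $\ell_z:\pi_1(Y)\to\mathbb{Z}$ be the total linking number of the ordinary strands with the strands of colour $z$. Set
$$\psi(g)=\prod_z(\text{value of }z)^{\ell_z(g)}.$$
For an $\F B_\tau$-module $L$, the $\pi_1(Y)$-module $\widetilde L=\psi\otimes\varphi^*L$ is a local system on $Y$. So $\pi_1(X)$ acts by monodromy on the Borel--Moore homology of $C$ with these coefficients. The \emph{induced homological representation} is
$$\HH(\tau,L)=\Ind_{\pi_1(X)}^{B_n}H_k^{\BM}(C;\widetilde L).$$

If $k=0$, this is just induced from $\widetilde L$. Suppose that $\dim L=1$. If $\tau$ consists of one arc colour, we get the reduced Burau representation. If it consists of two equal arc colours, we get the Lawrence--Krammer representation.

Let $C_0\subseteq C$ be the subspace where all the mobile points lie on the $n-1$ open segments between consecutive punctures. The inclusion $C_0\subseteq C$ induces an isomorphism on Borel--Moore homology, for every local system on $C$. This is \cite[Lemma 3.1]{Big3}; see \cite[Section 2]{PS} for coloured points and arbitrary coefficients. It is needed only for the upper bounds on dimensions. The space $C_0$ is a disjoint union of open $k$-cells. Counting these cells and the cosets of $\pi_1(X)$, we obtain
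\begin{equation}\label{dimH}
\dim\HH(\tau,L)=\frac{\nu(\tau)\dim L}{r!}\prod_{i=0}^{j-1}(n-i)\prod_{i=0}^{k-1}(n-1+i)\leq\binom{n+r-1}{r}\nu(\tau)\dim L.
\end{equation}

\begin{lemma}\label{real}
There is a character $\varepsilon$ of $B_\tau$, independent of $L$, such that $\HH(\tau,L)_\tau$ has a $B_\tau$-submodule isomorphic to $L\otimes\varepsilon$.
\end{lemma}

\begin{proof}
The product $Q$ of the interiors of $c_1,\ldots,c_k$ is a properly embedded open $k$-cell in $C$, containing the base point. Each $v\in L$ extends to a flat section of $\widetilde L$ over $Q$. It therefore defines a class $[Q,v]\in H_k^{\BM}(C;\widetilde L)\subseteq\HH(\tau,L)$.

The map $v\mapsto[Q,v]$ is injective. Indeed, let $I_a$ be a small open interval about the middle of $c_a$, and let $O_a$ be the full vertical strip of $D$ over $I_a$. Then $O=\prod_aO_a\cong(0,1)^k\times[0,1]^k$ is an open subset of $C$. Restriction to $O$ sends $[Q,v]$ to $v\in L\cong H_k^{\BM}(O;\widetilde L)$.

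Suppose that a braid in $\pi_1(X)$ is given by an isotopy of $D$ whose final map preserves $Q$ and its base point. Let $g\in\pi_1(Y)$ be the track of the punctures and the mobile points. By the definition of monodromy, the braid sends $[Q,v]$ to
\begin{equation}\label{mono}
\pm\,\psi(g)\,[Q,\varphi(g)v],
\end{equation}
where the sign records the effect on the orientation of $Q$.

For an element of $K_\kappa$ we have $\varphi(g)=1$ and the sign is $+$. Moreover, $\psi(g)=1$ for a half-twist along a free arc, while for a loop round a particle $\psi(g)$ is the value of that particle. This is condition (1) of Definition \ref{Wk}.

Let $c=c_a$ have value $q$. The half-twist $\sigma_c$ reverses the orientation of $Q$. Each end of $c$ makes half a turn round the mobile point, so $\sigma_c$ multiplies $[Q,v]$ by $-q$. Now take $c'$ as in Definition \ref{Wk}, and a $3$-disc $\Delta\supseteq c\cup c'$ avoiding the other particles. Let $R$ be the first Borel--Moore homology of $\Delta$ minus its punctures, with rank one coefficients of monodromy $q$ round each puncture. This is the reduced Burau module of $B(\Delta)$, with basis $[c],[c']$, and $N_cN_{c'}[c]=q[c]$ holds in it. The punctures of $\Delta$ are ordinary, so taking the product with the other arcs and with $v$ gives a $B(\Delta)$-map $R\to H_k^{\BM}(C;\widetilde L)$. It sends $[c]$ to $[Q,v]$. This proves \eqref{bur}, and hence $[Q,v]\in\HH(\tau,L)_\tau$.

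Finally, the image of $b\in B_\tau$ in $B_n$ is given by an isotopy which keeps the arcs straight and horizontal. For its track $g$ we have $\varphi(g)=b$. The factor $\pm\psi(g)$ in \eqref{mono} is then a character $\varepsilon(b)$ which does not involve $L$.
\end{proof}

\section{Proof of the Main Theorem}\label{final}

The Main Theorem is contained in the following more precise statement.

\begin{theo}\label{main2}
Let $n\geq5$, let $\tau$ be a type of size $r\leq(n-2)/4$, and let $L$ be an irreducible $\F B_\tau$-module.
\begin{itemize}
\item[(1)] Up to isomorphism, there is a unique irreducible $\F B_n$-module $V=V(\tau,L)$ with $V_\tau\cong L$. It is a composition factor of $\HH(\tau,L\otimes\varepsilon^{-1})$.
\item[(2)] $\binom{n-2r}{r}\nu(\tau)\dim L\leq\dim V(\tau,L)\leq\binom{n+r-1}{r}\nu(\tau)\dim L$.
\item[(3)] The isomorphism class of $V(\tau,L)\otimes\chi_\lambda$ determines $\lambda$, $\tau$ and $L$.
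\item[(4)] Every irreducible $\F B_n$-module of dimension less than $2^{\lfloor n/5\rfloor}$ is a twist of some $V(\tau,L)$, with $r<\lfloor n/5\rfloor$.
\end{itemize}
\end{theo}

\begin{proof}
By (F3), the results of Section \ref{generated} apply to any module $W$ generated by a $B_\tau$-submodule of $W_\tau$.

(1) By Lemma \ref{real}, $\HH(\tau,L\otimes\varepsilon^{-1})_\tau$ contains a submodule $U\cong L$. Let $V$ be an irreducible quotient of $\F B_nU$. The image of $U$ generates $V$, so it is non-zero and isomorphic to $L$. It lies in $V_\tau$, and hence equals $V_\tau$ by Proposition \ref{rigid}.

Let $V'$ be another irreducible module with $V'_\tau\cong L$. Let $U'\subseteq V\oplus V'$ be the graph of an isomorphism $V_\tau\to V'_\tau$, and set $W=\F B_nU'$. By Proposition \ref{rigid}, $W_\tau=U'$. So $W$ contains neither $V_\tau$ nor $V'_\tau$, and therefore $W\cap V=W\cap V'=0$. The two projections of $W$ are thus injective and non-zero, whence $V\cong W\cong V'$.

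(2) This follows from Lemma \ref{lower} and \eqref{dimH}.

(3) Suppose that $V=V(\tau,L)\cong V(\tau',L')\otimes\chi_\lambda$, where $\tau'$ has size $r'\leq(n-2)/4$. The standard configuration of type $\tau'$ has at least $n-2r'\geq2r+2$ free punctures, so it admits a system $d$ of $r+1$ free arcs. Then $N_d$ multiplies some non-zero vector of $V$ by $(\lambda-1)^{r+1}$. On the other hand, $N_dV=0$ by Lemma \ref{surg}. Hence $\lambda=1$. By symmetry we may now assume that $r\leq r'$. Proposition \ref{rigid} gives $\tau'=\tau$, and then $L'\cong V_\tau\cong L$.

(4) Let $V$ be irreducible of dimension less than $2^{\lfloor n/5\rfloor}$. By Proposition \ref{exist}, after a twist we have $V_\tau\neq0$ for a type $\tau$ of size $r<\lfloor n/5\rfloor$. In particular $n\geq4r+2$. An irreducible $B_\tau$-submodule $L$ of $V_\tau$ generates $V$, so $V_\tau=L$ by Proposition \ref{rigid}. Thus $V\cong V(\tau,L)$.
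\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
One checks that $(n-4)(n-5)\leq2^{\lfloor n/5\rfloor}$ for $n\geq60$, and that $\binom{n-6}{3}\leq2^{\lfloor n/5\rfloor}$ for $n\geq85$. Also $(n-4)(n-5)\leq\binom{n-6}{3}$ for $n\geq60$. So in both parts we may assume that $V=V(\tau,L)$, with $r<\lfloor n/5\rfloor$ and $\dim V<\binom{n-6}{3}$. If $r\geq4$, then
$$\binom{n-2r}{r}\geq\binom{n-2r}{4}\geq\frac{(3n/5-1)^4}{24}>\frac{n^3}{6}.$$
Hence Theorem \ref{main2}(2) forces $r\leq2$. The group $B_\tau$ is then abelian, so $\dim L=1$. By \eqref{dimH}, $\dim V\leq n(n-1)$, which proves (2).

If $r=0$, then $V$ is trivial. If $r=1$, we get (a) or (b). If $r=2$, then $\dim V\geq\nu(\tau)\binom{n-4}{2}$. Under the hypothesis of (1) this gives $\nu(\tau)=1$. So the two colours are equal, and we get (c) or (d).
\end{proof}

\begin{proof}[Proof of Corollary \ref{faithful}]
Suppose that $W$ is a faithful module with $\dim W<\binom{n-4}{2}$. We may assume that the field is algebraically closed. Let $K$ be the kernel of the reduced Burau representation over $\mathbb{Z}[q^{\pm1}]$. It is non-trivial for $n\geq5$ \cite{Moo,Big1}. Setting $q=1$ shows that $K$ lies in the pure braid group $P_n$. It meets the centre of $B_n$ trivially, because the full twist acts as $q^n$.

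By Corollary \ref{gap}(1), on each composition factor of $W$ either $K$ acts by scalars or $P_n$ acts through an abelian group. So $[K,K]$ acts trivially on all the composition factors. As $W$ is faithful, $[K,K]$ is nilpotent, and hence $K$ is soluble.

Let $F$ be the kernel of the map $P_n\to P_{n-1}$ which forgets the last strand. It is a non-abelian free group, so its soluble normal subgroup $K\cap F$ is trivial. Therefore $K$ centralises $F$. But the centraliser of $F$ in $P_n$ is the centre of $B_n$, a standard consequence of the faithfulness of Artin's action (see \cite{Bir}). Hence $K=1$, a contradiction.

The last assertion follows, since the Lawrence--Krammer representation gives a faithful complex representation of dimension $\binom n2$ \cite{Big2,Kra}.
\end{proof}

\end{document}
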